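# Contractive projections and disjointness preservers on noncommutative $L^p$-spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be an arbitrary von Neumann algebra and $1<p<\infty$, $p\ne2$. We show that the contractive projections on $L^p(M)$ correspond bijectively, through the Mazur map, to the faithful normal contractive projections of $M$ onto JW\*-subtriples. This solves a problem of Arazy and Friedman. We also determine all bounded disjointness preserving maps, and all not necessarily surjective isometries, between arbitrary noncommutative $L^p$-spaces. This answers two questions of Sherman.

## 1. Introduction

Operators $x,y$ are *disjoint* if $x^*y=0=xy^*$. Li, Tsai, Wang and Wong [LTWW] determined the disjointness preserving linear maps between matrix spaces. They deduced the form of triple homomorphisms and of nonsurjective Schatten $p$-isometries, and asked for techniques that work in infinite dimensions. There the relation between disjointness, triple products and $p$-norms is the subject of two long-standing problems about the Haagerup spaces $L^p(M)$. We solve both. Scalars are complex throughout.

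### Contractive projections

Andô [An] described the contractive projections on commutative $L^p$-spaces. Arazy and Friedman [AF] did so for Schatten classes and posed the problem for general $L^p(M)$. For $p=1$, Friedman and Russo [FR2] showed that the ranges are preduals of JW\*-triples.

For $p>1$ and general $M$, the known structure theorems assume that the projection is 2-positive [AR], positive [Ar1], or contractively decomposable (Arhancet; see also [Bo]). The recent paper [Ar2] treats 2-contractive projections of finite rank or for special exponents, and records the general problem as open.

Write $x=u(x)|x|$ for the polar decomposition and $x^{[s]}=u(x)|x|^s$ for the *Mazur map*. A *subtriple* of $M$ is a subspace closed under $(a,b,c)\mapsto ab^*c+cb^*a$. A *triple expectation* is a weak\*-continuous contractive projection $E$ of $M$ onto a subtriple. Let $E_*$ be its preadjoint on $L^1(M)$ for the pairing $\langle x,y\rangle=\operatorname{tr}(xy^*)$. We call $E$ *faithful* if $u(\rho)\in\operatorname{ran}E$ for every $\rho\in\operatorname{ran}E_*$.

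**Theorem A.** *Let $M$ be any von Neumann algebra and $1<p<\infty$, $p\neq2$. For a subset $X\subset L^p(M)$ the following are equivalent.*

1. *$X$ is the range of a contractive projection.*
2. *$X=\{\rho^{[1/p]}:\rho\in\operatorname{ran}E_*\}$ for a faithful triple expectation $E$ on $M$.*
3. *$X^{[p/q]}$ is a closed linear subspace of $L^q(M)$ for every $1\le q<\infty$.*

*The expectation $E$ is unique. Its range is the weak\*-closed span of $\{u(x):x\in X\}$.*

A contractive projection on $L^p(M)$ is determined by its range. So Theorem A classifies the projections themselves, and the classification does not depend on $p$.

### Disjointness preservers and isometries

Yeadon [Ye] described the $L^p$-isometries for semifinite algebras; see [LZ] for disjointness preservers in that setting. For general algebras, the form of an isometry is known when it is surjective [S1], when it is a 2-isometry [JRS], and when $p=1$ or the domain algebra is approximately semifinite [S2]. Sherman asked whether every isometry has the form in (b) below, and whether that formula always defines an isometry [S2, Questions 1.1 and 1.3].

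**Theorem B.** *Let $M,N$ be any von Neumann algebras and $1\le p<\infty$.*

*(a) The bounded linear disjointness preserving maps $T:L^p(M)\to L^p(N)$ are exactly those given by*
$$T(\varphi^{1/p})=w(\varphi\circ F)^{1/p}\qquad(\varphi\in M_*^+).$$
*Here $J:M\to N$ is a normal Jordan \*-homomorphism, $w\in N$ satisfies $w^*w=J(1)$, and $F:N\to M$ is a normal positive map with $F(1)$ central and $F(J(x))=F(1)x$.*

*(b) If $p\neq2$, the linear isometries $L^p(M)\to L^p(N)$ are exactly those given by*
$$T(\varphi^{1/p})=w(\varphi\circ J^{-1}\circ E)^{1/p},$$
*with $J,w$ as above, $J$ injective, and $E$ a normal positive contractive projection of $N$ onto $J(M)$.*

Sections 3–6 prove Theorem A. Section 7, which is independent of them, proves Theorem B.

## 2. Preliminaries

As in [Te], $L^q=L^q(M)$ consists of $\tau$-measurable operators affiliated with the core $\widetilde M$, with $L^\infty=M$ and $L^1=M_*$. For $q<\infty$ the norm topology is the measure topology. We write $q'$ for the conjugate exponent, $\dagger$ for adjoints with respect to $\langle\cdot,\cdot\rangle$, and $x\bullet y=\frac12(xy+yx)$. Mazur maps are homeomorphisms $L^q\to L^{q/s}$. They commute with multiplication by unitaries on either side and are additive on disjoint pairs.

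For $a,b\in M$ and a partial isometry $u$, put
$$D(a,b)x=ab^*x+xb^*a,\qquad Q_ux=ux^*u.$$
The *Peirce projections* are
$$P_2(u)x=uu^*xu^*u,\quad P_0(u)x=(1-uu^*)x(1-u^*u),\quad P_1(u)=1-P_2(u)-P_0(u).$$
They are quadratic polynomials in $D(u,u)=2P_2(u)+P_1(u)$. Their ranges $L^q_j(u)$ are respected by the Mazur maps. We identify $L_2^q(u)$ with $L^q(u^*uMu^*u)$ through $y\mapsto u^*y$. An element with polar part $u$ then becomes positive and faithful.

If $k\in L^q$ and $u=u(k)$, then $D(a,u)k=a|k|+|k^*|a$. Hence, for $\eta\in L^{q'}$ not disjoint from $k$,
$$\langle D(u(\eta),u)k,\eta\rangle=\operatorname{tr}(|k||\eta|)+\operatorname{tr}(|k^*||\eta^*|)>0.\tag{2.1}$$
Similarly, for $q=1$ and $a\in M$,
$$\langle D(a,u)k,a\rangle=0\ \Longrightarrow\ au^*=0=u^*a.\tag{2.2}$$

Given a faithful positive $h\in L^q$, an element $a\in M$ is *entire* if $it\mapsto h^{it}ah^{-it}$ extends to an entire function $z\mapsto h^zah^{-z}$. This function is bounded on vertical strips.

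We use the following facts.

**(F1)** Let $1<q<\infty$. Then $x^{[q-1]}$ is, up to a scalar, the unique norming functional of $x\in L^q$. So a contractive projection $P$ satisfies $\operatorname{ran}P^\dagger=(\operatorname{ran}P)^{[q-1]}$. Also, if $V\subsetneq W$ are closed subspaces of $L^q$, there is $0\ne y\in W$ such that $y^{[q-1]}$ annihilates $V$: take $y$ with $\|y\|=\operatorname{dist}(y,V)$.

**(F2)** If $h\geq0$ and $hy+yh=0$, then $hy=yh=0$. Indeed $y$ commutes with $h^2$, hence with $h$.

**(F3)** Call $y$ *tangent* to a closed subset $C$ of a Banach space at $x\in C$ if $\operatorname{dist}(x+ty,C)=o(t)$ as $t\downarrow0$. The forward flow of a Lipschitz vector field that is tangent to $C$ at every point of $C$ preserves $C$ (Nagumo, Brezis, Martin [Ma]).

**(F4)** Let $f$ be entire and bounded on vertical strips. If $f(x_j+it)+f(x_j-it)=0$ for all real $t$ and two distinct reals $x_0,x_1$, then $f=0$. Indeed $f$ is odd about both points, hence periodic, hence constant.

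**(F5)** If $F$ is a positive unital map and $a=a^*$, then $F(a^2)\ge F(a)^2$. Equality implies $F(a\bullet y)=F(a)\bullet F(y)$ for all $y$ [St2].

## 3. Local structure of a contractive projection

In this section $2<p<\infty$, $P$ is a contractive projection on $L^p$ with range $X$, and $Y=\operatorname{ran}P^\dagger=X^{[p-1]}$. We begin by differentiating the duality map, an idea used in [An], [AF] and [Ar2].

**Lemma 3.1.** *If $h\in X$ and $u=u(h)$, then $P$ commutes with $Q_u$ and with each $P_j(u)$.*

*Proof.* Pass to $2\times2$ matrices over $M$, composing $P$ with the compression to a corner. Then $u$ extends to a unitary, and multiplying by its adjoint we may assume $h\ge0$. We drop $u$ from the notation for $Q$, $P_j$ and $L^q_j$.

Put $r=p-1$, $\alpha=p/2-1$ and $\mathcal H=L^2_2\oplus L^2_1$. Define $\Lambda:L^p\to\mathcal H$ by $\Lambda y=h^\alpha y+yh^\alpha$. Its adjoint is given by the same formula. By (F2), $\Lambda$ has kernel $L_0^p$ and dense range.

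Define a self-adjoint operator $\delta$ on $L_2^2$ by $h^{it}\xi h^{-it}=e^{2it\delta}\xi$, and set
$$f_+(t)=\frac{\cosh rt}{4\cosh t\,\cosh^2\alpha t},\qquad f_-(t)=\frac{\sinh rt}{4\sinh t\,\cosh^2\alpha t}.$$
These functions are even and continuous, tend to $1$ at infinity, and satisfy $0<f_+<f_-$. On $\mathcal H$ let
$$m=\tfrac12(f_-+f_+)(\delta)\oplus1,\qquad n=\tfrac12(f_--f_+)(\delta)\oplus0.$$
Both operators are bounded, positive, and commute with $Q$. Moreover $m$ is invertible and $n$ has support $P_2$. We claim that
$$\frac{d}{dt}\Big|_{t=0}(h+ty)^{[r]}=\Lambda^\dagger(m+nQ)\Lambda y\qquad(y\in L^p).\tag{3.1}$$

Take self-adjoint $a,a'\in M$, a self-adjoint $b\in uMu$ commuting with $h$, and $y_0\in L^p_0$. At $t=0$, the curve $e^{ita}(h+tbh+ty_0)e^{ita'}$ and its image under $x\mapsto x^{[r]}$ have derivatives
$$y=iah+iha'+bh+y_0\quad\text{and}\quad iah^r+ih^ra'+rbh^r.\tag{3.2}$$

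These $y$ form a dense real subspace. Indeed, suppose $\operatorname{Re}\langle y,\eta\rangle=0$ for all of them. Then $P_0\eta=0$, $h\eta^*=\eta h$ and $\eta^*h=h\eta$. So $\eta\in L_2^{p'}$, and $\eta=\eta^*$ by (F2). Thus $\eta$ commutes with $h$, and the choice $b=u(\eta)$ gives $\eta=0$.

The map $x\mapsto x^{[r]}$ is Lipschitz on bounded sets [Ri]. It therefore suffices to check that the right side of (3.1) sends the first vector in (3.2) to the second. This is immediate for $y_0$, for the $P_1$-components, and for $bh$, since $f_-(0)=r/4$. What remains of $y$ is the sum of a skew-adjoint anticommutator with $h$ and a self-adjoint commutator with $h$. So we need
$$\Lambda^\dagger f_\pm(\delta)\Lambda(ha\pm ah)=h^ra\pm ah^r\qquad(a\in uMu).$$
For $c\in uMu$ put $\xi=h^{p/4}ah^{p/4}$ and $\zeta=h^{p/4}ch^{p/4}$. Then
$$\Lambda(ha\pm ah)=2\cosh(\alpha\delta)(e^{\delta}\pm e^{-\delta})\xi,\qquad \Lambda(h^{1/2}ch^{1/2})=2\cosh(\alpha\delta)\zeta.$$
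Both sides of the desired identity, paired with $h^{1/2}ch^{1/2}$, thus equal $\int(e^{rt}\pm e^{-rt})\,d\mu_{\xi,\zeta}(t)$, where $\mu$ is the spectral measure of $\delta$. This proves (3.1).

For $y\in X$ the left side of (3.1) lies in $Y=(\ker P)^\perp$. Apply this to $y$ and $iy$, and put $V=m^{1/2}\Lambda$ and $C=nm^{-1}$. We find that both $VX$ and $CQVX$ are orthogonal to $V\ker P$. Hence $\overline{VX}=(V\ker P)^\perp$, and the orthogonal projection $\Pi$ onto this space satisfies $\Pi V=VP$.

The space $\overline{VX}$ is invariant under $CQ$, hence under $(CQ)^2=C^2$, hence under the strong limit $Q=\lim_{\varepsilon\downarrow0}(C+\varepsilon)^{-1}CQ$. Since $Q$ is symmetric for the real inner product, $\Pi$ commutes with $Q$ and with $Q^2=P_2$. As $VQ=QV$ and $\ker V=L_0^p$, we obtain
$$PL_0^p\subset L_0^p,\qquad (1-P_0)[P,Q]=0,\qquad(1-P_0)[P,P_2]=0.\tag{3.3}$$

By the first relation, $PP_0$ is a contractive projection with range in $X$. By (F1) its adjoint $P_0P^\dagger$ has range in $Y$, so $P_0Y\subset Y$. The adjoint of the third relation then gives $P_2Y\subset Y$. So the maps $e^{itD(u,u)}$ preserve $Y$. They commute with Mazur maps, so they also preserve $X$. Thus each $P_j$ preserves $X$ and $Y$, that is, it commutes with $P$. Finally $[P,Q]$ has range in $L^p_2\cap L^p_0=0$. ∎

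**Lemma 3.2.** *If $X$ contains a faithful positive element $h$, then $P$ is positive.*

*Proof.* By Lemma 3.1, $P$ commutes with $Q_1:y\mapsto y^*$. Let $x=x^*\in X$. We show that $|x|\in X$.

Let $z=\varepsilon h+ix$ with $\varepsilon>0$. Since $\operatorname{Re}z$ is faithful, $w=u(z)$ is unitary. Let $e$ be the spectral projection of $w$ for the closed left half-plane and $g=e|z|e$. Then $eze=wg$, so
$$\varepsilon\operatorname{tr}(hg^{p-1})=\operatorname{Re}\operatorname{tr}(wg^p)\le0.$$
Hence $g=0$ and $e=0$. Thus $w=e^{ia}$ with $a=a^*$, where the spectral projections $e_n$ of $a$ for $[-\frac\pi2+\frac1n,\frac\pi2-\frac1n]$ increase to $1$.

By Lemma 3.1, $P$ commutes with the invertible isometry $U=Q_wQ_1:y\mapsto wyw$. Let $Hy=ay+ya$. Choose a smooth $2\pi$-periodic function $\sum c_je^{ijt}$ equal to $t$ for $|t|\le\pi-\frac2n$. Then $\sum c_jU^j=H$ on $e_nL^pe_n$. This is clear when $ae_n$ has finite spectrum, and follows in general by norm approximation.

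Both $U$ and $H$ commute with compression by $e_n$. Therefore $\langle PHy,\eta\rangle=\langle HPy,\eta\rangle$ whenever $y=e_nye_n$ and $\eta=e_n\eta e_n$. By density $PH=HP$, so $ax+xa\in X$.

Let $\varepsilon\to0$. Then $|z|\to|x|$, so $w|x|\to ix$ and $wx_\pm\to\pm ix_\pm$. Approximating the argument function on the closed right semicircle by trigonometric polynomials gives $ax_\pm\to\pm\frac\pi2x_\pm$. Hence $ax+xa\to\pi|x|$, and $|x|\in X$.

Finally let $y\ge0$ and $x=Py$. Then $x_-\in X$, so $x_-^{p-1}\in Y$ and
$$0\le\langle y,x_-^{p-1}\rangle=\langle x,x_-^{p-1}\rangle=-\|x_-\|^p.$$
Thus $Py\geq0$. ∎

A *Jordan expectation* is a positive unital projection on a von Neumann algebra that preserves some faithful normal positive functional. It is automatically normal.

**Corollary 3.3.** *Let $h\in X$ and $u=u(h)$. Under the identification of Section 2, there is a Jordan expectation $E_u$ on $L_2^\infty(u)$ that preserves $\operatorname{tr}(h^p\,\cdot)$ and whose range $A_u$ satisfies $X\cap L_2^p(u)=\overline{h^{1/2}A_uh^{1/2}}$.*

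*Proof.* By Lemmas 3.1 and 3.2, $P$ restricts to a positive projection on $L_2^p(u)$ fixing $h$. We lift it as in [AR, Ar1]. The order interval $[0,h]$ equals $\{h^{1/2}xh^{1/2}:0\le x\le1\}$, so
$$P(h^{1/2}xh^{1/2})=h^{1/2}E_u(x)h^{1/2}$$
defines a positive unital projection $E_u$. Pairing with $h^{p-1}\in Y$ gives the invariance. ∎

## 4. The Jordan case

**Proposition 4.1.** *Let $E$ be a Jordan expectation on $M$ with range $A$. For $1\le q<\infty$ put $V_q=(\operatorname{ran}E_*)^{[1/q]}$.*

1. *$A$ is a Jordan \*-subalgebra, each $V_q$ is a closed linear subspace, and $V_q\bullet V_{q'}\subset V_1$ for $q>1$.*
2. *The polar parts of elements of $V_q$ lie in $A$, and include all projections of $A$.*
3. *If $k\in V_q$ is positive and faithful, then $V_q=\overline{A\bullet k}=\overline{k^{1/2}Ak^{1/2}}$. Moreover $A$ is invariant under $a\mapsto k^{it}ak^{-it}+k^{-it}ak^{it}$, and its entire elements are weak\*-dense in it.*

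*Proof.* Fix any faithful positive $d\in\operatorname{ran}E_*$. Put $\varphi=\operatorname{tr}(d\,\cdot)$ and $\sigma_t(x)=d^{it}xd^{-it}$. By (F5) and faithfulness of $\varphi$, the range $A$ is a Jordan \*-subalgebra and $E(a\bullet x)=a\bullet E(x)$ for $a\in A$ (compare [ES]). So $E$ is an orthogonal projection for the inner product $\varphi(x\bullet y^*)$. In particular $E_*(x\bullet d)=E(x)\bullet d$. Since $M\bullet d$ is dense by (F2), $\operatorname{ran}E_*=\overline{A\bullet d}$.

*Step 1: $E$ commutes with $\sigma_t+\sigma_{-t}$.* This is due to Haagerup and Størmer [HS]; here is a proof. A positive unital $\varphi$-preserving map induces a contraction on $L^2$ through the embedding $x\mapsto d^{1/4}xd^{1/4}$ [HJX, Theorem 5.1]. So $E$ induces an orthogonal projection $E_2$.

Under this embedding $\varphi(x\bullet y^*)$ is the form of $R=\frac12(\Delta^{1/2}+\Delta^{-1/2})$, where $\Delta$ is the modular operator. The space $d^{1/4}Md^{1/4}$ is a form core, being dense and invariant under $f(\log\Delta)$ for $f\in C_c^\infty(\mathbb R)$. As $E_2$ is also orthogonal for this form, it commutes with $R$. Hence it commutes with $\Delta^{it}+\Delta^{-it}$, which is a function of $R$.

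It follows that Gaussian averages of $\sigma_t$ commute with $E$. So entire elements are weak\*-dense in both $A$ and $\ker E$.

*Step 2: for $a,b\in A$ and real $s,t$,*
$$\sigma_s(a)\sigma_t(b)+\sigma_{-t}(b)\sigma_{-s}(a)\in A.\tag{4.1}$$
For entire $a,b\in A$ and entire $c\in\ker E$, consider
$$f(x,y,z)=\operatorname{tr}(ad^xbd^ycd^z+d^zcd^ybd^xa),\qquad x+y+z=1.$$
Moving the powers of $d$ together defines $f$ as an entire function on this complex plane, bounded when the real parts are bounded. Let $\Omega$ be the set of real points where $f$ vanishes for all such $a,b,c$.

The vertices $(1,0,0)$, $(0,1,0)$, $(0,0,1)$ lie in $\Omega$. Indeed $abc+cba$ and its permutations are combinations of iterated Jordan products of $a,b,c$, so they lie in $\ker E\subset\ker\varphi$.

Next, $f(x+it,y-it,z)+f(x-it,y+it,z)$ is $f(x,y,z)$ with $b$ replaced by $\sigma_t(b)+\sigma_{-t}(b)$. The other two pairs of variables behave in the same way, with $c$ or $a$ in place of $b$. By Step 1 and (F4), a real line on which one coordinate is constant lies in $\Omega$ as soon as two of its points do. This applies first to the three lines joining the vertices, and then to every line $x=x_0\neq1$. Therefore $f\equiv0$.

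Evaluate at $(i(t-s),\frac12-it,\frac12+is)$. The element $g$ in (4.1) then satisfies $\operatorname{tr}(gd^{1/2}cd^{1/2})=0$. By separate weak\*-continuity this holds for all $a,b\in A$ and $c\in\ker E$. Since $E_2$ is orthogonal, $g\in A$.

*Step 3: a Jordan subalgebra of the core.* Let $\widetilde A\subset\widetilde M$ be the weak\*-closed span of the spaces $d^{it}Ad^{it}$, $t\in\mathbb R$. We have
$$2(d^{is}ad^{is})\bullet(d^{it}bd^{it})=d^{i(s+t)}\big(\sigma_{-t}(a)\sigma_s(b)+\sigma_{-s}(b)\sigma_t(a)\big)d^{i(s+t)}.$$
So $\widetilde A$ is a Jordan \*-algebra by (4.1). It contains all bounded Borel functions of $d$. We claim that $\widetilde A\cap M=A$.

Represent $\widetilde M=M\rtimes_\sigma\mathbb R$ on $L^2(\mathbb R,H)$, with $x\in M$ acting by $s\mapsto\sigma_{-s}(x)$ and $d^{it}$ by translation. For a real even unit vector $g\in L^2(\mathbb R)$, compression to $g\otimes H$ sends $d^{it}ad^{it}$ to
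$$\int g(s+t)g(s-t)\,\sigma_{-s}(a)\,ds.$$
The weight is even in $s$, so this lies in $A$ by Step 1. The compression therefore maps $\widetilde A$ into $A$. For $x\in\widetilde A\cap M$ we get $\int g(s)^2\sigma_{-s}(x)\,ds\in A$. Letting $g^2$ concentrate at $0$ gives $x\in A$.

*Step 4: conclusion.* Let $\mathcal J$ be the closure of $\widetilde A$ in the measure topology. It is a Jordan \*-algebra containing all positive powers of $d$.

For $f\in C_c(0,\infty)$, the map $x\mapsto u(x)f(|x|)$ preserves $\widetilde A$, by approximation with odd polynomials. It has the form $x\mapsto xg(x^*x)$ with $g\in C_c(0,\infty)$, so it is continuous in measure. Bounded convergence in measure implies weak\* convergence, so this map sends $\mathcal J$ into $\widetilde A$. Letting $f(t)$ increase to $1$, or to $t^s$, we get $u(x)\in\widetilde A$ and $x^{[s]}\in\mathcal J$ for all $x\in\mathcal J$.

Thus the closed subspaces $\mathcal J\cap L^q$ are Mazur images of one another, and their polar parts lie in $\widetilde A\cap M=A$. Also $\operatorname{ran}E_*=\overline{A\bullet d}\subset\mathcal J$. If $\rho\in\mathcal J\cap L^1$, then $\rho-E_*\rho$ lies in $\mathcal J$ and annihilates $A$. It therefore annihilates its own polar part and is zero. Hence $V_q=\mathcal J\cap L^q$ for all $q$. This proves 1. It also proves 2, since a projection $e\in A$ is the support of $ed^{1/q}e$.

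For 3, take $d=k^q$. Both $A\bullet k$ and $k^{1/2}Ak^{1/2}$ lie in $V_q$. We have seen that the first is dense when $q=1$. For $q>1$ it is dense by (F1), because $\langle u(\eta)\bullet k,\eta\rangle>0$ for $0\neq\eta\in V_{q'}$. For entire $a\in A$,
$$2a\bullet k=k^{1/2}\big(k^{1/2}ak^{-1/2}+k^{-1/2}ak^{1/2}\big)k^{1/2},$$
and the middle factor lies in $A$ by Step 1 and analytic continuation. So the second space is dense too. ∎

## 5. From local to global linearity

In this section $1\le p<\infty$ and $X\subset L^p$ is a closed subspace. Put $K_q=X^{[p/q]}$ for $1\le q<\infty$, and $\mathcal U=\{u(x):x\in X\}$. Each $K_q$ is closed, and is stable under scalar multiples and disjoint sums. We assume that for every $u\in\mathcal U$:

- **(H1)** $D(u,u)X\subset X$.
- **(H2)** $K_1\cap L_2^1(u)=\operatorname{ran}(E_u)_*$ for a Jordan expectation $E_u$ on $L_2^\infty(u)$, with range $A_u$.

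Let $\mathfrak g$ be the set of operators $Dx=\alpha x+x\beta$, with $\alpha,\beta\in M$, such that both $D$ and $D^\dagger:x\mapsto\alpha^*x+x\beta^*$ preserve $X$. We let these operators act on all the spaces $L^q$. Then $\mathfrak g$ is a complex Lie algebra, spanned by the elements $D-D^\dagger$. Their exponentials are two-sided multiplications by unitaries. These preserve $X$, hence also $\mathcal U$ and every $K_q$. A direct computation gives
$$[D,D(a,b)]=D(Da,b)-D(a,D^\dagger b).\tag{5.1}$$

A projection $e$ of $A_u$ lies in $\mathcal U$, so $D(e,u)=D(e,e)\in\mathfrak g$. By the spectral theorem, $D(a,u)\in\mathfrak g$ for all $a\in A_u$. By (5.1), $[D(a,u),D(u,b)]=2D(a,b)-D(u,D(u,a)b)$. Therefore
$$D(a,b)\in\mathfrak g\qquad(a,b\in A_u).\tag{5.2}$$

Fix $k\in K_q$ and $u=u(k)$. Commutation with $D(u,u)$ splits $\mathfrak g$ into eigenspaces $\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$, and $\mathfrak g_j$ maps $L^q_i(u)$ into $L^q_{i+j}(u)$, read as $0$ if $i+j\notin\{0,1,2\}$. Elements of $\mathfrak g_{-1}$ can be written with
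$$\alpha=(1-uu^*)\alpha uu^*,\qquad \beta=u^*u\beta(1-u^*u).\tag{5.3}$$
Equivalently, they are the operators $D(a,u)\in\mathfrak g$ with $a\in L_1^\infty(u)$. Put
$$\mathcal W(k)=K_q\cap L_2^q(u),\qquad\mathcal T(k)=\overline{\mathfrak g_{-1}k}\subset L^q_1(u).$$
By Proposition 4.1, $\mathcal W(k)$ is a closed linear subspace. It is preserved by $e^{t(D-D^\dagger)}$ for $D\in\mathfrak g_0$, and hence by $\mathfrak g_0$.

**Lemma 5.1.** *Every vector in $\mathcal W(k)+\mathcal T(k)+(K_q\cap L_0^q(u))$ is tangent to $K_q$ at $k$. Moreover $e^DK_q\subset K_q$ for all $D\in\mathfrak g$.*

*Proof.* Let $y_2\in\mathcal W(k)$, $y_0\in K_q\cap L_0^q(u)$ and $D\in\mathfrak g_{-1}$. The curve $e^{t(D-D^\dagger)}(k+ty_2+ty_0)$ lies in $K_q$. Since $D^\dagger k=0$, its initial velocity is $y_2+Dk+y_0$. The tangent vectors at $k$ form a closed set, which gives the first claim.

For any $D\in\mathfrak g$ and any $k\in K_q$, the vector $Dk=D_0k+D_{-1}k$ is therefore tangent at $k$. Apply (F3). ∎

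**Lemma 5.2.** *Let $1<q<\infty$. Suppose that for every $h\in X$, with $u=u(h)$ and $k=h^{[p/q]}$:*

*(a) if $a\in L_1^\infty(u)$ and $D(a,u)h\in X$, then $D(a,u)k\in\mathcal T(k)$;*

*(b) no nonzero element of $K_{q'}\cap L_1^{q'}(u)$ annihilates $\mathcal T(k)$.*

*Then $K_q$ is linear, $P_2(u)K_q\subset\mathcal W(k)$, and $P_1(u)K_q\subset\mathcal T(k)$.*

*Proof. Step 1: $\mathfrak g_{-1}\mathcal W(k)\subset\mathcal T(k)$ and $\mathfrak g_0\mathcal T(k)\subset\mathcal T(k)$.* Let $D\in\mathfrak g_{-1}$ be as in (5.3), and let $b\in u^*A_u$ be entire for $|h|$. Put
$$B=D(ub,u)\in\mathfrak g_0,\qquad b_z=|h|^zb|h|^{-z},\qquad a(z)=\alpha ub_z+ub_{-z}\beta\in L_1^\infty(u).$$
For every $s>0$ we have $D(a(z),u)h^{[s]}=\alpha ub_z|h|^s+u|h|^sb_{-z}\beta$. In particular,
$$D(a(0),u)h^{[s]}=[D,B]h^{[s]},\qquad D(a(s),u)h^{[s]}=BDh^{[s]}.\tag{5.4}$$

Let $f(z)$ be the class of $D(a(z),u)h$ in $L^p/X$. By (5.4) with $s=1$, $f(0)=f(1)=0$ for every $b$. Replacing $b$ by $b_{it}+b_{-it}\in u^*A_u$ replaces $f(z)$ by $f(z+it)+f(z-it)$. So $f\equiv0$ by (F4).

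Now (a) and (5.4) with $s=p/q$ give $BDk\in\mathcal T(k)$. Hence $DBk=[D,B]k+BDk\in\mathcal T(k)$. The vectors $Bk$ are dense in $\mathcal W(k)$ by Proposition 4.1, which proves the first inclusion. The second follows from $D_0Dk=[D_0,D]k+DD_0k$.

*Step 2: $P_j(v)K_q\subset K_q$ for $v\in\mathcal U$.* Let $D\in\mathfrak g$ and $k\in K_q$, and decompose $D$ with respect to $u=u(k)$. Then
$$D^2k=\big(D_0^2+[D_1,D_{-1}]\big)k+\big(D_{-1}D_0+D_0D_{-1}\big)k+D_{-1}^2k.$$
The first term lies in $\mathcal W(k)$, and the second in $\mathcal T(k)$ by Step 1. The third equals $\lim_{t\to\infty}2t^{-2}e^{tD_{-1}}k$, so it lies in $K_q\cap L^q_0(u)$.

By Lemma 5.1, every quadratic polynomial in $D$ is thus a tangent vector field on $K_q$. Take $D=D(v,v)$. By (F3), $e^{t(P_j(v)-1)}$ preserves $K_q$ for $t\geq0$. Let $t\to\infty$.

*Step 3: $K_q\cap L_1^q(u)\subset\mathcal T(k)$.* Let $k'$ belong to the left side and $v=u(k')$. Since $v\in L^\infty_1(u)$, we have $D(v,v)\in\mathfrak g_0$. So $P_2(v)$ preserves $\mathcal T(k)$.

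Let $W'=\mathcal W(k')\cap L_1^q(u)$, a closed subspace containing $k'$. As $\mathcal T(k)\subset\overline{\operatorname{span}}K_q$, Step 2 gives $P_2(v)\mathcal T(k)\subset\mathcal T(k)\cap W'$. Suppose $W'\not\subset\mathcal T(k)$. By (F1) there is $0\ne y\in W'$ such that $\eta=y^{[q-1]}$ annihilates $\mathcal T(k)\cap W'$. Since $\eta=P_2(v)\eta$, it annihilates all of $\mathcal T(k)$. This contradicts (b).

*Step 4: linearity.* By Steps 2 and 3 and Lemma 5.1, every $k'\in K_q$ is tangent to $K_q$ at every point. Applying (F3) to the constant vector field $k'$ gives $K_q+k'\subset K_q$. ∎

## 6. Proof of Theorem A

### 3 ⇒ 1

This is Calvert's argument [Ca]. Let $Y=X^{[p-1]}$. Pairing with $x^{[p-1]}$ gives $\|x+z\|\ge\|x\|$ for $x\in X$ and $z\in Y^\perp$. So $X\oplus Y^\perp$ is closed, and the projection onto $X$ is contractive. The annihilator of this sum is $X^\perp\cap Y=0$, so the sum is all of $L^p$.

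### 2 ⇒ 3

Let $Z=\operatorname{ran}E$. By [FR1], every contractive projection $E$ on $M$ satisfies $ED(a,b)=ED(a,b)E$ for $a,b$ in its range. As $Z$ is a subtriple, $E$ commutes with these operators, and so does $E_*$.

We apply Section 5 with exponent $1$ to $K_1=\operatorname{ran}E_*$. We have $D(Z,Z)\subset\mathfrak g$ and $\mathcal U\subset Z$, so (H1) holds. For $h\in K_1$ and $u=u(h)$, the restriction of $E$ to $L_2^\infty(u)$ is a unital contraction, hence positive, and it preserves the faithful functional given by $h$. So (H2) holds.

Condition (b) of Lemma 5.2 follows from (2.1). For (a), suppose $D(a,u)h\in K_1$ and put $c=a-Ea$. Then $D(c,u)h\in K_1$, while $c$ annihilates $K_1$. By (2.2), $D(c,u)=0$. Hence $D(a,u)=D(Ea,u)\in\mathfrak g_{-1}$, which gives (a). So $K_q$ is linear for every $q$.

### 1 ⇒ 2

By (F1) we may replace the projection by its adjoint and assume $p>2$. Then (H1) and (H2) hold by Lemma 3.1, Corollary 3.3 and Proposition 4.1.

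*Step 1: $\mathcal T(h)=X\cap L_1^p(u)$ for $h\in X$ and $u=u(h)$.* Otherwise, by (F1), there is $0\ne y\in X\cap L_1^p(u)$ such that $\eta=y^{[p-1]}$ annihilates $\mathcal T(h)$. Let $w=u(h+y)$ and $D=D(w,w)$. We have $\langle h,\eta\rangle=0$, $\langle Dh,\eta\rangle=\langle D_{-1}h,\eta\rangle=0$, and $D(h+y)=2(h+y)$. Therefore
$$\operatorname{tr}(ww^*|y^*|^p)+\operatorname{tr}(w^*w|y|^p)=\langle Dy,\eta\rangle=2\|y\|^p.$$
This forces $y\in L_2^p(w)$, and then $h\in L_2^p(w)$. So $u$ and $u(y)$ lie in $A_w$, and $D(u(y),u)\in\mathfrak g_{-1}$ by (5.2). This contradicts (2.1).

*Step 2: Lemma 5.2 applies for $1<q<p$.* Put $s=p/q$ and $k=h^{[s]}$. Define a bounded map $\Gamma:L^p\to L^q$ by
$$\Gamma y=|h^*|^{s-1}y+y|h|^{s-1}.$$
For $a\in L_1^\infty(u)$ it sends $D(a,u)h$ to $D(a,u)k$. By Step 1 it therefore maps $X\cap L_1^p(u)$ into $\mathcal T(k)$, which gives (a). If $0\neq y\in X\cap L_1^p(u)$ and $t=p/q'$, then
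$$\langle\Gamma y,y^{[t]}\rangle=\operatorname{tr}(|h^*|^{s-1}|y^*|^{1+t})+\operatorname{tr}(|h|^{s-1}|y|^{1+t})>0,$$
which gives (b).

*Step 3: $K_1$ is linear.* Let $\rho,\omega\in K_1$ have polar parts $u,v$. The $L^1$-valued function
$$G(z)=|\rho^*|^{1-z}v|\omega|^z+v|\omega|^z|\rho|^{1-z}$$
is weakly continuous on $0\le\operatorname{Re}z\le1$ and holomorphic inside. Here powers are taken on the supports.

Let $z=1/q\in(1/p,1)$. The map $y\mapsto|\rho^*|^{1-z}y+y|\rho|^{1-z}$ kills $L_0^q(u)$ and sends $\mathcal T(\rho^{[z]})$ into $\mathcal T(\rho)$. By Proposition 4.1 it sends $\mathcal W(\rho^{[z]})$ into $\mathcal W(\rho)$. Applying it to $\omega^{[z]}$ and using Lemma 5.2, we get $G(z)\in\mathcal W(\rho)\oplus\mathcal T(\rho)$. By analytic continuation this holds on the closed strip. At $z=1$ and $z=0$ we obtain
$$D(u,u)\omega\in\mathcal W(\rho)\oplus\mathcal T(\rho),\qquad D(v,u)\rho\in\mathcal W(\rho)\oplus\mathcal T(\rho).\tag{6.1}$$

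Also $P_0(u)\omega=\lim_{t\to\infty}e^{-tD(u,u)}\omega\in K_1$ by Lemma 5.1. So $\omega$ is tangent to $K_1$ at every $\rho$, and $K_1$ is linear by (F3).

*Step 4: the projection $E$.* Let $Z$ be the weak\*-closed span of $\mathcal U$. By (6.1),
$$D(a,u(\rho))\rho\in K_1\qquad(a\in Z,\ \rho\in K_1).\tag{6.2}$$
If $a\in Z$ annihilates $K_1$, then (6.2) and (2.2) give $au^*=0$ for all $u\in\mathcal U$. Hence $aa^*=0$. So the natural map $K_1\to L^1/Z_\perp$ has dense range. It is isometric because $\langle\rho,u(\rho)\rangle=\|\rho\|$, and so it is onto.

Thus $L^1=K_1\oplus Z_\perp$, and the projection $E_*$ onto $K_1$ is contractive. Its adjoint $E$ has range $Z\supset\mathcal U$.

*Step 5: $Z$ is a subtriple.* Note that $\mathfrak gZ\subset Z$, since the maps $e^{t(D-D^\dagger)}$ preserve $\mathcal U$. Let $a\in Z$, $\rho\in K_1$ and $u=u(\rho)$. By (6.1), $K_1\subset\mathcal W(\rho)+\mathcal T(\rho)+L_0^1(u)$. We check that $D(a,u)$ maps each summand into $K_1$.

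It kills $L_0^1(u)$. By Proposition 4.1, elements with polar part $u$ span a dense subspace of $\mathcal W(\rho)$, and (6.2) applies to them. For $D\in\mathfrak g_{-1}$ we have $D^\dagger u=0$, so (5.1) and (6.2) give
$$D(a,u)D\rho=D\,D(a,u)\rho-D(Da,u)\rho\in K_1.$$

By weak\*-continuity, $D(a,b)K_1\subset K_1$ for all $a,b\in Z$. The unitary multiplications $e^{itD(a,a)}$ then preserve $K_1$, hence $\mathcal U$, hence $Z$. So $D(a,a)Z\subset Z$, and $Z$ is a subtriple by polarization.

Finally, any faithful triple expectation $E'$ with $\operatorname{ran}E'_*=K_1$ has the same kernel as $E$, and its range contains $Z$. So $E'=E$. ∎

## 7. Proof of Theorem B

We use two standard facts.

- A Jordan \*-homomorphism $J$ is a sum $J_1+J_2$ of a \*-homomorphism and a \*-antihomomorphism, where $J_1(1),J_2(1)$ are orthogonal central projections of the von Neumann algebra generated by $J(M)$ [St1].
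- If $\mathcal E$ is a faithful normal conditional expectation onto a subalgebra, then $\varphi^{1/p}\mapsto(\varphi\circ\mathcal E)^{1/p}$ extends to a linear isometric bimodule map, the *canonical embedding* (see [S2]).

**Lemma 7.1.** *Let $S:L^p(M)\to L^p(N)$ be bounded and linear, with $S(a\xi b)=\lambda(a)S(\xi)\pi(b)$ for \*-homomorphisms $\lambda,\pi$. Assume that $\pi(1)$ is the join of the right supports of the range of $S$. Then $S$ has the form in Theorem B(a), with $J=\pi$.*

*Proof.* If projections $e_i$ increase to $e$, then $\xi e_i\to\xi e$ for all $\xi$. So $\pi$ is normal. Discarding a central summand on which $S$ vanishes, we may assume that $\pi$ is injective.

Let $h=\varphi^{1/p}$ have support $e$, and let $S(h)=w_hk$ be the polar decomposition. Since $Mh$ is dense in $L^pe$, the support of $k$ is $\pi(e)$. For entire $x\in eMe$ write $x_z=h^zxh^{-z}$. Applying $S$ to $hx=x_1h$ and $x_1^*h=hx_2^*$ gives
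$$S(h)\pi(x)=\lambda(x_1)S(h),\qquad S(h)^*\lambda(x_1)=\pi(x_2)S(h)^*.$$
Hence $k^2\pi(x)=\pi(x_2)k^2$.

Let $f\in\widetilde N$ be the spectral projection of $k$ for $[1/n,n]$. The entire function $z\mapsto fk^{-z}\pi(x_z)k^zf$ is bounded on vertical strips and has period $2$, so it is constant. Letting $n\to\infty$ gives
$$\pi(h^{it}xh^{-it})=k^{it}\pi(x)k^{-it}.$$

Put $\psi=\operatorname{tr}(k^p\,\cdot)$. By Takesaki's theorem [Ta] there is a $\psi$-preserving conditional expectation of $\pi(e)N\pi(e)$ onto $\pi(eMe)$. Let $\iota:L^p(eMe)\to L^p(N)$ be the associated canonical embedding.

The functionals $\psi\circ\pi$ and $\varphi$ on $eMe$ have the same modular group. So $\psi\circ\pi=\varphi(c^p\,\cdot)$ for a positive $c$ affiliated with the center of $eMe$. Testing $S$ on central cut-downs of $h$ gives $c\le\|S\|$. Now $k=\iota(ch)$, so $S(hx)=w_h\iota(chx)$ for $x\in eMe$. By density,
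$$S(\xi)=w_h\,\iota(c\xi)\qquad(\xi\in eL^pe).\tag{7.1}$$

The $\sigma$-finite projections form a directed set increasing to $1$. By (7.1), the $w_h$ are restrictions of a single partial isometry $w$ with $w^*w=\pi(1)$. Also by (7.1), the map $\varphi\mapsto|S(\varphi^{1/p})|^p$ is additive on $M_*^+$. Let $F:N\to M$ be the dual of its linear extension.

Then $S(\varphi^{1/p})=w(\varphi\circ F)^{1/p}$, and (7.1) gives $eF(\pi(x))e=c^p\,exe$ for $x\in M$. In particular $eF(1)e=c^p$ is central in $eMe$. Letting $e\uparrow1$ gives $F(\pi(x))=F(1)x=xF(1)$. ∎

### Necessity in (a)

The algebra $M$ is a direct sum of a properly infinite algebra and of algebras with faithful finite normal traces. The restrictions of $T$ to these summands have disjoint ranges, so we may treat them separately.

In each case we split $T=T_1+T_2$ with disjoint ranges, where $T_1$ satisfies the hypotheses of Lemma 7.1 for $M$, and $T_2$ satisfies them for $M^{\rm op}$. Here $L^p(M^{\rm op})$ is identified with $L^p(M)$ by $\varphi^{1/p}\leftrightarrow\varphi^{1/p}$, which exchanges the two module actions. Adding the two sets of data $(J,w,F)$ then gives the assertion.

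*Finite case.* This is Yeadon's argument [Ye]. Use the trace to regard $M$ as a dense subspace of $L^p(M)$, and let $T(1)=wk$ be the polar decomposition. For a projection $e$, the sum $T(1)=T(e)+T(1-e)$ is disjoint. So $T(e)=wkJ(e)$, where the right support $J(e)$ of $T(e)$ commutes with $k$.

By the spectral theorem, for each $x\in M$ we have $T(x)=wkJ(x)$ for a unique $J(x)\in w^*wNw^*w$. Uniqueness makes $J$ linear, so $J$ is a Jordan \*-homomorphism with values commuting with $k$. Take $T_j(\xi)=T(\xi)J_j(1)$, with $\pi=J_j$ and $\lambda=wJ_j(\cdot)w^*$.

*Properly infinite case.* For a projection $e$, let $\ell(e)$ and $r(e)$ be the joins of the left and right supports of $T(eL^pe)$. Let $e\perp f$, so that $\ell(e)\perp\ell(f)$ and $r(e)\perp r(f)$. Let $\xi\in fL^pe$. As in [LTWW], for every real $\gamma\neq0$ the elements
$$\gamma|\xi|+(\xi+\xi^*)+\gamma^{-1}|\xi^*|,\qquad \gamma^{-1}|\xi|-(\xi+\xi^*)+\gamma|\xi^*|$$
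are disjoint. Put $A=T|\xi|$, $B=T|\xi^*|$ and $C=T(\xi+\xi^*)$. Comparing powers of $\gamma$ in the disjointness relations for the images gives
$$C^*C=A^*A+B^*B,\qquad CC^*=AA^*+BB^*,\qquad A^*C=C^*B.$$

The first two identities show that the left and right supports of $C$ are the sums of those of $A$ and $B$. The third and its adjoint give $A^*CA^*=B^*CB^*=0$. Therefore
$$C=\ell(e)Cr(f)+\ell(f)Cr(e).$$
The elements $\xi+\xi^*$ span $fL^pe+eL^pf$. It follows that $\ell$ and $r$ are additive on orthogonal projections. Taking $f=1-e$, it also follows that
$$T(x\xi+\xi x)=\ell(x)T(\xi)+T(\xi)r(x)\qquad(\xi\in L^p)\tag{7.2}$$
for every projection $x$.

Since $M$ has no type $\mathrm I_2$ summand, bounded finitely additive vector-valued measures on its projections extend to bounded linear maps [BW]. So $\ell$ and $r$ extend to Jordan \*-homomorphisms $\ell_1+\ell_2$ and $r_1+r_2$, and (7.2) holds for all $x\in M$. Taking the commutator of the instances of (7.2) for $a$ and $b$ gives, with $x=ab-ba$,
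$$T(x\xi-\xi x)=(\ell_1-\ell_2)(x)\,T(\xi)-T(\xi)\,(r_1-r_2)(x).$$
Combining this with (7.2),
$$T(x\xi)=\ell_1(x)T(\xi)+T(\xi)r_2(x),\qquad T(\xi x)=\ell_2(x)T(\xi)+T(\xi)r_1(x).\tag{7.3}$$

Every $x\in M$ is a sum of two commutators. Indeed, choose isometries $s_1,s_2\in M$ with orthogonal ranges and put $y=\sum_{n\ge0}s_2^ns_1xs_1^*s_2^{*n}$. Then $x=[s_1^*,s_1x]+[s_2^*,s_2y]$. So (7.3) holds for all $x$.

Taking $x=1$ gives $\ell_j(1)T(\xi)=T(\xi)r_j(1)$. Call this element $T_j(\xi)$. By (7.3),
$$T_1(a\xi b)=\ell_1(a)T_1(\xi)r_1(b),\qquad T_2(a\xi b)=\ell_2(b)T_2(\xi)r_2(a),$$
which is the required splitting.

### Sufficiency in (a)

Discard the summand where $F(1)=0$ and divide $F$ by $F(1)$. This only removes the bounded central factor $F(1)^{1/p}$ from the argument of $T$. So we may assume that $F(1)=1$ and $F\circ J=\mathrm{id}$. By (F5),
$$F(J(x)\bullet y)=x\bullet F(y).\tag{7.4}$$
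In particular $F$ splits along central decompositions of $M$, and we may consider the same two cases. We claim that
$$F\big(J_1(x)y+yJ_2(x)\big)=xF(y).\tag{7.5}$$

If $M$ is properly infinite, this follows from (7.4) exactly as (7.3) followed from (7.2).

Suppose $M$ has a faithful finite normal trace $\tau$, and put $\psi=\tau\circ F$. By (7.4), $\psi$ vanishes on $J(e)yJ(1-e)+J(1-e)yJ(e)$ for every projection $e$. So $\psi$ commutes with $J(M)$ and with the von Neumann algebra it generates, and $\tau(aF(y))=\psi(J(a)y)$. Both sides of (7.5), multiplied on the left by any $a\in M$, therefore have trace $\psi(J(ax)y)$. This proves the claim.

Taking $x=1$ in (7.5) shows that $F=F_1+F_2$, where $F_j(y)=F(J_j(1)yJ_j(1))$. By (7.5) and its adjoint, $F_1$ and $F_2$ are normal positive bimodule maps over $M$ and $M^{\rm op}$ respectively. So, after compression to its support, each $F_j$ is the central element $F_j(1)$ times a faithful normal conditional expectation.

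Hence the formula for $T$ defines $w$ times a disjoint sum of two maps $\xi\mapsto\iota_j(F_j(1)^{1/p}\xi)$, with $\iota_j$ canonical embeddings. This map is linear and preserves disjointness. It is isometric because $F_1(1)+F_2(1)=1$.

### Proof of (b)

Sufficiency was just shown, with $F=J^{-1}\circ E$. Conversely, for $p\ne2$ two elements are disjoint if and only if
$$\|x+y\|^p+\|x-y\|^p=2\|x\|^p+2\|y\|^p$$
by [RX]. So an isometry $T$ preserves disjointness, and (a) applies. Since $\varphi(F(1))=\|T(\varphi^{1/p})\|^p=\varphi(1)$ for all $\varphi$, we have $F(1)=1$. Thus $F\circ J=\mathrm{id}$, and $E=J\circ F$ is the required projection. ∎
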